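\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Dmax}{d_{\max}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\head}{\operatorname{head}}
\newcommand{\tail}{\operatorname{tail}}
\newcommand{\norm}[1]{\lVert #1\rVert_\infty}

\title{Cost-Preserving Unsplittable Flows with Logarithmic Additive Error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how closely a single-source flow can be matched by an unsplittable one. Dinitz, Garg and Goemans showed that no edge load has to grow by more than the largest demand $\Dmax$. If the cost must not grow either, or if loads must also be bounded from below, as in the conjectures of Goemans and of Morell and Skutella, then the known errors for general acyclic digraphs grow polynomially with the loads. We prove that every flow $x$ with $k$ demands in an acyclic digraph can be rounded in polynomial time to an unsplittable flow of no larger cost that differs from $x$ by $\Oh(\log k)\cdot\Dmax$ on every edge. We also obtain the bound $\varepsilon\cdot x(e)+\Oh(\log^3(1/\varepsilon))\cdot\Dmax$, which is independent of the size of the instance. For arbitrary source-sink pairs, we show that a logarithmic additive violation suffices in graphs of bounded treewidth, and that this is tight for digraphs.
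\end{abstract}

\section{Introduction}
In a network flow problem, $k$ demands have to be sent from their sources to their sinks through a graph $G=(V,E)$. Linear programming finds a cheapest way to do so, but it may spread a demand over many paths. A flow that uses just one path for each demand is called \emph{unsplittable}. Making a flow $x$ unsplittable can change the load $x(e)$ of an edge by almost the largest demand $\Dmax$, as one sees by spreading a single demand over many parallel edges. The basic question of the area is when an additive error of about this size is enough, however large the loads are.

Kleinberg~\cite{Kle96} introduced the problem for demands with a common source. In this setting, Dinitz, Garg and Goemans~\cite{DGG99} proved that there is always an unsplittable flow $y$ with $y(e)\le x(e)+\Dmax$ for all $e$. Two conjectured strengthenings have guided much of the later work. Goemans conjectured that $y$ can be chosen to cost no more than $x$. Morell and Skutella~\cite{MS22} conjectured that in acyclic digraphs one can achieve $|y(e)-x(e)|\le\Dmax$. Swamy, Traub, Vargas Koch and Zenklusen~\cite{STVZ26} showed that a two-sided bound implies a cost-preserving one with twice the error. Both conjectures were refuted in their exact form in 2026, the first by Rybin (see~\cite{RHQ26}) and the second by B\'erczi, Liu, Reis and Tarnawski~\cite{BLRT26}. The counterexamples leave the underlying question open: how large does the additive error have to be?

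Good bounds are known in special cases. Error $\Dmax$ is possible if the demands divide one another~\cite{Sku02,MS22}, and in series-parallel digraphs~\cite{MSW25}. Traub, Vargas Koch and Zenklusen~\cite{TVZ24} obtained error $2\Dmax$, with costs, in planar acyclic digraphs. A logarithmic bound for prefix-constrained matroid bases is proved in~\cite{BLRT26}, and it covers the networks that model weighted carpooling. In general acyclic digraphs, however, all bounds that we are aware of grow polynomially with the loads. Skutella~\cite{Sku02} preserves the cost with $y(e)\le 2x(e)+\Dmax$. Morell and Skutella~\cite{MS22} achieve $x(e)/2-\Dmax\le y(e)\le 2x(e)+\Dmax$. Randomized rounding~\cite{RT87} has an error of order $\sqrt{x(e)\Dmax\log|E|}+\Dmax\log|E|$.

Our main result removes this dependence on the loads. In every acyclic digraph, we round a single-source flow with two-sided error $\Oh(\log k)\cdot\Dmax$ and with no increase in cost. Thus both conjectures hold, simultaneously, up to a logarithmic factor. A variant of the algorithm has an error that is polylogarithmic in $\max_e x(e)/\Dmax$ and independent of $k$ and $G$. We do not settle whether $\Oh(\Dmax)$ is possible.

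For arbitrary source-sink pairs in undirected graphs, an additive violation of $\Oh(\Dmax)$ was proved for cycles by Schrijver, Seymour and Winkler~\cite{SSW98}, and for outerplanar graphs by Alem\'an-Espinosa and Kumar~\cite{AK25}; see~\cite{AS26,AKPS26,PS26} for better constants and further classes of instances. It is asked in~\cite{AK25} whether such a bound extends to classes like series-parallel graphs, where the cut-condition does not characterize feasibility. Our approach gives a logarithmic bound for all graphs of bounded treewidth.

\section{Definitions and Preliminaries}
We identify a path with its characteristic vector in $\{0,1\}^E$. A path may consist of a single vertex. Inequalities between vectors hold coordinatewise, all input data are rational, and $\log$ has base $2$.

\subsection{Multicommodity Flows}
An instance consists of a directed or undirected graph $G=(V,E)$, possibly with parallel edges, and a set $D$ of $k$ demands. A demand $g$ has a source $s_g$, a sink $t_g\neq s_g$ and a value $d(g)>0$, and we write $\Dmax:=\max_g d(g)$. A \emph{flow} $x$ for $D$ distributes each value $d(g)$ over paths from $s_g$ to $t_g$. The \emph{load} $x(e)$ is the total amount sent through $e$, and we also write $x$ for the vector of loads. Given edge costs $w\in\R^E$, the cost of $x$ is $w^\top x$. Given capacities $c\in\R^E_{\ge0}$, we call $x$ \emph{feasible} if $x\le c$. As in~\cite{AK25}, an unsplittable flow $y$ is \emph{$\alpha$-feasible} if $y(e)\le c(e)+\alpha\cdot\Dmax$ for all $e$.

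\subsection{Single-Source Flows}
In a \emph{single-source} instance, $s_g=s$ for all $g$. The sinks need not be distinct. The \emph{excess} of $z\in\R^E$ at a vertex is its inflow minus its outflow.

Suppose that $G$ is an acyclic digraph. If $z\ge0$ has nonnegative excess at every vertex other than $s$, then $z$ is a nonnegative combination of at most $|E|$ paths starting at $s$, with integer coefficients if $z$ is integral. So we may identify the flows for $D$ with the vectors $x\ge0$ that have excess $\sum_{g:t_g=v}d(g)$ at each $v\ne s$. Every such vector can be written in polynomial time as
\begin{equation}\label{eq:decomp}
x=\sum_{g\in D}d(g)f_g,
\end{equation}
where $f_g$ is a convex combination of at most $|E|$ paths from $s$ to $t_g$. The next statement is the integrality of minimum-cost flows, applied with the entries of $z/\lambda$ rounded down and up as bounds.

\begin{proposition}\label{prop:int}
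Let $\lambda>0$, and let $z\ge0$ be a vector whose excesses are integer multiples of $\lambda$. One can compute in polynomial time a vector $z'\ge0$ with the same excesses, whose entries are integer multiples of $\lambda$, such that $\norm{z'-z}\le\lambda$ and $w^\top z'\le w^\top z$.
\end{proposition}

This is the only external fact needed for our main theorem. The further results use the following two theorems, which hold in all digraphs.

\begin{theorem}[Dinitz--Garg--Goemans~\cite{DGG99}]\label{thm:dgg}
Given a single-source flow $x$, one can compute in polynomial time an unsplittable flow $y$ with $y(e)\le x(e)+\Dmax$ for all $e$.
\end{theorem}

\begin{theorem}[Skutella~\cite{Sku02}]\label{thm:sku}
Given a single-source flow $x$ and costs $w\ge0$, one can compute in polynomial time an unsplittable flow $y$ with $w^\top y\le w^\top x$ and $y(e)\le 2x(e)+\Dmax$ for all $e$.
\end{theorem}

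In acyclic digraphs, Theorem~\ref{thm:sku} holds for costs of arbitrary sign. Indeed, add $\pi(v)-\pi(u)$ to the cost of each edge $(u,v)$, where $\pi$ grows quickly along a topological order. This makes the costs nonnegative and shifts the cost of all flows for $D$ by the same amount.

\subsection{Discrepancy}
\begin{theorem}[Beck--Fiala~\cite{BF81}]\label{thm:bf}
If every column of a matrix $A$ has $\ell_1$-norm at most $\Delta$, then one can compute in polynomial time a vector $\chi$ with entries $\pm1$ such that $\norm{A\chi}\le2\Delta$.
\end{theorem}

\section{Our Contributions}
Our main result bounds the cost and the deviation in both directions.

\begin{theorem}\label{thm:main}
Let $x$ be a single-source flow for $k$ demands in an acyclic digraph, and let $w\in\R^E$. One can compute in polynomial time an unsplittable flow $y$ with $w^\top y\le w^\top x$ and
\[
|y(e)-x(e)|\le(120\ln k+20)\cdot\Dmax\qquad\text{for all }e\in E.
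\]
\end{theorem}

We have not optimized the constants. The theorem has the following consequences.

\begin{corollary}\label{cor}
Let $\alpha:=120\ln k+20$.
\begin{enumerate}
\item[(a)] Every single-source flow $x$ in an acyclic digraph is a convex combination of unsplittable flows $y$ with $\norm{y-x}\le\alpha\cdot\Dmax$.
\item[(b)] In any directed or undirected graph with nonnegative costs, a feasible single-source flow can be converted in polynomial time into an $\alpha$-feasible unsplittable flow of no larger cost.
\end{enumerate}
\end{corollary}
\begin{proof}
If (a) failed, some rational $w$ would satisfy $w^\top y>w^\top x$ for each of the finitely many such $y$, contrary to Theorem~\ref{thm:main}. For (b), direct the flow paths away from the source, cancel all flow on cycles, and apply Theorem~\ref{thm:main} to the support of what remains.
\end{proof}

Our second bound does not depend on the size of the instance.

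\begin{theorem}\label{thm:free}
Let $x$ and $w$ be as in Theorem~\ref{thm:main}. For each of the following guarantees, one can compute in polynomial time an unsplittable flow $y$ that meets it and has $w^\top y\le w^\top x$.
\begin{enumerate}
\item[(a)] If $L\ge2$ and $\norm{x}\le L\cdot\Dmax$, then $\norm{y-x}\le\Oh(\log^3L)\cdot\Dmax$.
\item[(b)] For a given $\varepsilon\in(0,\frac12]$, we have $|y(e)-x(e)|\le\varepsilon\cdot x(e)+\Oh(\log^3(1/\varepsilon))\cdot\Dmax$ for all $e\in E$.
\end{enumerate}
\end{theorem}

For comparison, rounding the demands to powers of $1+\varepsilon$ and treating each value separately leads to an additive term of order $\Dmax/\varepsilon$. Our last result allows arbitrary source-sink pairs.

\begin{theorem}\label{thm:tw}
Let $G$ be a directed or undirected graph with $m\ge2$ edges, given with a tree decomposition of width $\tau\ge1$ of its underlying graph. Let $x$ be a feasible multicommodity flow in $G$.
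\begin{enumerate}
\item[(a)] An $\Oh(\tau^2\log m)$-feasible unsplittable flow can be computed in polynomial time.
\item[(b)] For costs $w\ge0$, an $\Oh(\tau^2\log m+\tau\log^2m)$-feasible unsplittable flow of cost at most $w^\top x$ can be computed in polynomial time.
\end{enumerate}
Moreover, a violation of $\Omega(\log m)\cdot\Dmax$ can be unavoidable in digraphs of treewidth at most $3$.
\end{theorem}

\subsection{Overview of Techniques}
We group the demands by powers of two, as in~\cite{KS02,Sku02}, so assume that all values lie in $(\frac12,1]$. Each iteration gives final paths to a constant fraction of the demands, keeps the others fractional, and changes the total flow by $\Oh(1)$ on each edge. The newly routed demands are \emph{not} required to stay close to their own share of the flow. Their deviation may be large, and the remaining demands absorb it.

This is easy to arrange when several demands wait at each sink. We then select about half of them, reserve one full unit of flow for each, and round the reserved flow to unit paths by integrality. A selected demand $g$ takes $d(g)$ from its path and returns the other $1-d(g)$ to the remaining demands.

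The difficulty is that every demand may have its own sink and be spread over many paths. We therefore \emph{pin} each flow path at one of its vertices, so that the portions after the pins put constant load on every edge, while each pin receives several units of flow. There are then far fewer pins than demands. By linear algebra, many demands can be concentrated on a single path without changing the amount at any pin. To keep these paths from piling up, we first put half of each demand on one path, so that no amount needs to more than double.

Pinning many demands at once is the main device of~\cite{AK25}, where the pins come from the faces of an outerplanar graph. The linear algebra step is partial colouring with block constraints, as used by Bohus~\cite{Boh90} for permutations and in~\cite{BLRT26} for prefix constraints. There the blocks are intervals of a given order. Our pins provide such blocks in an arbitrary acyclic digraph, and the reuse of leftover flow handles the part of the network before them.

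Section~\ref{sec:main} proves Theorem~\ref{thm:main}. Theorems~\ref{thm:free} and~\ref{thm:tw} are proved in Sections~\ref{sec:free} and~\ref{sec:tw}.

\section{Unsplittable Flows in Acyclic Digraphs}\label{sec:main}
In this section and the next, $G$ is an acyclic digraph and all demands have source $s$. If a path $p$ starting at $s$ is pinned at a vertex $h(p)$, we write $\head(p)$ for its part from $s$ to $h(p)$ and $\tail(p)$ for the rest. The following lemma chooses the pins.

\begin{lemma}\label{lem:pin}
Let $\theta>0$, and consider a finite family of paths $p$ starting at $s$, with masses $\mu_p>0$. One can choose in polynomial time a vertex $h(p)$ on each $p$ such that:
\begin{enumerate}
\item[(a)] for every edge $e$, the paths with $e\in\tail(p)$ have total mass less than $\theta$;
\item[(b)] for every $v\ne s$, the paths with $h(p)=v$ have total mass either $0$ or at least $\theta$.
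\end{enumerate}
\end{lemma}
\begin{proof}
Process the vertices $v\neq s$ in reverse topological order. If the paths that contain $v$ and are not yet pinned have total mass at least $\theta$, pin all of them at $v$. At the end, pin the remaining paths at $s$. This ensures (b). If $e=(u,v)$ lies in $\tail(p)$, then $p$ contains $v$ and was still unpinned after $v$ had been processed. Such paths have total mass less than $\theta$, which proves (a).
\end{proof}

Call an instance \emph{normalized} if $d(g)\in(\frac12,1]$ for all $g$. A \emph{partial routing of $x$ with error $\eta$} consists of a set $F\subseteq D$, a path $Q_g$ from $s$ to $t_g$ for each $g\in F$, and a flow $x'$ for $D\setminus F$, such that the vector $X:=x'+\sum_{g\in F}d(g)Q_g$ satisfies
\[
\norm{X-x}\le\eta\qquad\text{and}\qquad w^\top X\le w^\top x.
\]

\begin{theorem}\label{thm:round}
Given a flow $x$ for a normalized instance with $k$ demands, one can compute in polynomial time a partial routing with error $\frac{11}2$ and $|F|\ge(k-4)/10$.
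\end{theorem}

We first show how this implies the main result.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that the instance is normalized, and let $N\ge2$ be a common denominator of the demand values. While at least five demands remain, do the following. Round the current flow to multiples of $1/N$ by Proposition~\ref{prop:int}, apply Theorem~\ref{thm:round}, fix the paths $Q_g$, and continue with $x'$ and $D\setminus F$. The first rounding only serves to keep the encoding length polynomial over all iterations.

One iteration changes the sum of the fixed flow and the current flow by at most $\frac12+\frac{11}2=6$ on each edge, and does not increase its cost. If $k_i$ demands remain after $i$ iterations, then $k_{i+1}-4\le\frac9{10}(k_i-4)$. Hence there are at most $10\ln k+1$ iterations. Route each of the at most four remaining demands on a cheapest path in its part of the decomposition~\eqref{eq:decomp}. This changes each load by at most $4$ and does not increase the cost. The total error is at most $60\ln k+10$.

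For a general instance and $j\ge0$, let $D_j$ consist of the demands with values in $(2^{-j-1}\Dmax,2^{-j}\Dmax]$. Using~\eqref{eq:decomp}, round the flow $\sum_{g\in D_j}d(g)f_g$ separately for each nonempty $D_j$, after scaling it by $2^j/\Dmax$. The errors sum to at most $\sum_{j\ge0}2^{-j}(60\ln k+10)\cdot\Dmax=(120\ln k+20)\cdot\Dmax$.
\end{proof}

\subsection{Description of the Algorithm}\label{sec:alg}
The algorithm for Theorem~\ref{thm:round} has three steps.

\paragraph{Step 1: Choosing main paths.}
Write $x$ as in~\eqref{eq:decomp}. The vector $f:=\sum_gf_g$ has integer excesses. Round it by Proposition~\ref{prop:int} with $\lambda=1$, and decompose the result as $\sum_gP_g$, where $P_g$ is a path from $s$ to $t_g$. Let $r_g:=d(g)-\frac12\in(0,\frac12]$ and
\[
\hat x:=\sum_{g\in D}\Big(\frac12P_g+r_gf_g\Big)=x+\frac12\Big(\sum_{g\in D}P_g-f\Big).
\]
Then $\hat x$ is a flow for $D$, and
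\begin{equation}\label{eq:hat}
\norm{\hat x-x}\le\tfrac12,\qquad w^\top\hat x\le w^\top x.
\end{equation}
We write $\hat x=\sum_p\mu_p\,p$ as a sum of \emph{pieces}, each of which is a path that has a mass and belongs to one demand. The \emph{main piece} of $g$ is $P_g$, with mass $\frac12$. Its \emph{secondary pieces} are the paths of $r_gf_g$, with total mass $r_g$. Different pieces may follow the same path.

For $\chi\in[-1,1]^D$ and a piece $p$ of $g$, define
\begin{equation}\label{eq:rho}
\rho_p:=\begin{cases}2r_g\chi_g&\text{if $p$ is the main piece,}\\-\chi_g&\text{if $p$ is a secondary piece.}\end{cases}
\end{equation}
We regard $\mu_p(1+\rho_p)$ as the new mass of $p$. Three properties are immediate.
\begin{enumerate}
\item[(P1)] Each $\rho_p$ is linear in $\chi$, and $|\rho_p|\le1$.
\item[(P2)] For each demand, the sum of $\mu_p\rho_p$ over its pieces is zero.
\item[(P3)] If $\chi_g=1$, then the new mass of the main piece of $g$ is $d(g)$.
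\end{enumerate}

\paragraph{Step 2: Pinning and concentrating.}
Apply Lemma~\ref{lem:pin} to all pieces, with $\theta=4$. Let $M_v:=\sum_{p:h(p)=v}\mu_p$, and call $v\ne s$ a \emph{hub} if $M_v>0$. Compute a vertex $\chi$ of the polytope
\begin{equation}\label{eq:poly}
\Big\{\chi\in[-1,1]^D:\ \sum_{g\in D}\chi_g=0,\quad\sum_{p:h(p)=v}\mu_p\rho_p=0\ \text{ for every hub }v\Big\},
\end{equation}
which is nonempty because it contains $0$. Use the new masses on the tails only:
\begin{equation}\label{eq:tilde}
\tilde x:=\sum_p\mu_p\head(p)+\sum_p\mu_p(1+\rho_p)\tail(p).
\end{equation}
The vector $-\chi$ is also a vertex of~\eqref{eq:poly}, and $\tilde x-\hat x$ is linear in $\chi$. We choose the sign of $\chi$ so that $w^\top\tilde x\le w^\top\hat x$.

\paragraph{Step 3: Routing to the pins.}
Let $S_v$ be the set of demands $g$ with $\chi_g=1$ whose main piece is pinned at $v$. For each hub $v$, choose $F_v\subseteq S_v$ of size $\min\{|S_v|,\lfloor M_v\rfloor\}$. Let $F$ be the union of $S_s$ and the sets $F_v$, and define
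\begin{equation}\label{eq:z}
z:=\sum_{v\text{ hub}}\frac{|F_v|}{M_v}\sum_{p:h(p)=v}\mu_p\head(p).
\end{equation}
Round $z$ by Proposition~\ref{prop:int} with $\lambda=1$, and decompose the result as $\sum_{g\in F}R_g$, where $R_g$ is a path from $s$ to $h(P_g)$. For $g\in F$, let $Q_g$ be $R_g$ followed by $T_g:=\tail(P_g)$. Return $F$, the paths $Q_g$, and
\begin{equation}\label{eq:rest}
x':=\Big(\tilde x-z-\sum_{g\in F}d(g)T_g\Big)+\sum_{g\in F}(1-d(g))R_g.
\end{equation}

\subsection{Proof of Correctness}

\begin{lemma}\label{lem:tilde}
The vector $\tilde x$ is a flow for $D$ with $\norm{\tilde x-x}\le\frac92$ and $w^\top\tilde x\le w^\top x$.
\end{lemma}
\begin{proof}
By (P1), $\tilde x\ge0$. The difference $\tilde x-\hat x=\sum_p\mu_p\rho_p\tail(p)$ has excess
\[
\sum_{p\text{ ends at }v}\mu_p\rho_p-\sum_{p:h(p)=v}\mu_p\rho_p
\]
at a vertex $v\ne s$. The first sum is zero by (P2), and the second is zero by~\eqref{eq:poly}. So $\tilde x$ is a flow for $D$. By (P1) and Lemma~\ref{lem:pin}(a), $\norm{\tilde x-\hat x}\le4$. Both bounds now follow from~\eqref{eq:hat} and the choice of sign.
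\end{proof}

\begin{lemma}\label{lem:count}
$|F|\ge(k-4)/10$.
\end{lemma}
\begin{proof}
The pieces have total mass at most $k$, and every hub has $M_v\ge4$. Hence~\eqref{eq:poly} has at most $k/4+1$ equations, and the number $q$ of coordinates of the vertex $\chi$ in $(-1,1)$ is at most $k/4+1$. Let $n_+$ and $n_-$ be the numbers of coordinates equal to $1$ and to $-1$. Then $n_++n_-=k-q$, and $\sum_g\chi_g=0$ gives $n_--n_+\le q$. Therefore $n_+\ge k/2-q\ge(k-4)/4$.

Let $v$ be a hub. The new masses of the pieces pinned at $v$ are nonnegative and sum to $M_v$. By (P3), each $g\in S_v$ contributes more than $\frac12$ to this sum, so $|S_v|\le2M_v$. Since $M_v\ge4$, we get $\lfloor M_v\rfloor\ge\frac45M_v\ge\frac25|S_v|$. Thus $|F_v|\ge\frac25|S_v|$, and $|F|\ge\frac25n_+\ge(k-4)/10$.
\end{proof}

We state the analysis of Step 3 in a form that can be reused in the next section.

\begin{lemma}\label{lem:finish}
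Let $\tilde x$ be a flow for a normalized instance and let $F\subseteq D$. For $g\in F$, let $T_g$ be a path from some vertex $h_g$ to $t_g$. Suppose that $z\ge0$ has excess $|\{g\in F:h_g=v\}|$ at every $v\ne s$, and that
\begin{equation}\label{eq:room}
z+\sum_{g\in F}d(g)T_g\le\tilde x.
\end{equation}
Then one can compute in polynomial time a partial routing of $\tilde x$ with error $1$ that routes $F$ and satisfies $\sum_{g\in F}d(g)Q_g(e)\ge(z(e)-1)/2$ for all $e$.
\end{lemma}
\begin{proof}
As in Step 3, round $z$ to $z'=\sum_{g\in F}R_g$, where $R_g$ is a path from $s$ to $h_g$. Let $Q_g$ be $R_g$ followed by $T_g$, which is a path because $G$ is acyclic. Define $x'$ by~\eqref{eq:rest}. Then $x'\ge0$, by~\eqref{eq:room} and $d(g)\le1$. Moreover,
\[
x'+\sum_{g\in F}d(g)Q_g=\tilde x+(z'-z).
\]
All excesses of $z'-z$ are zero, so $x'$ is a flow for $D\setminus F$. Proposition~\ref{prop:int} gives $\norm{z'-z}\le1$ and $w^\top(z'-z)\le0$. Finally, $\sum_{g\in F}d(g)Q_g(e)\ge z'(e)/2\ge(z(e)-1)/2$.
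\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
The vector $z$ in~\eqref{eq:z} has excess $|F_v|$ at each hub $v$, and excess zero at all other vertices except $s$. Since $|F_v|\le M_v$, it is at most the first sum in~\eqref{eq:tilde}. By (P1) and (P3), $\sum_{g\in F}d(g)T_g$ is at most the second sum. So Lemma~\ref{lem:finish} applies. Together with Lemma~\ref{lem:tilde}, it yields a partial routing of $x$ with error $\frac92+1$, and Lemma~\ref{lem:count} bounds $|F|$. There are at most $k(|E|+1)$ pieces, so all steps take polynomial time.
\end{proof}

\section{Proof of Theorem~\ref{thm:free}}\label{sec:free}
Theorem~\ref{thm:round} reduces the number of demands, but it need not reduce the load of any particular edge. We now make progress on all edges at once. For this we let the amounts at the pins change slightly, and control the effect on the heads with further levels of pins.

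\begin{lemma}\label{lem:load}
Let $x$ be a flow for a normalized instance with $\norm{x}\le L$, where $L\ge2$. Let $J:=\lceil\log L\rceil$ and $\beta:=2(J+1)$. One can compute in polynomial time a partial routing with error $3\beta^2$ such that $x'(e)\le\frac9{10}x(e)+3\beta^2$ for all $e$.
\end{lemma}

\subsection{Description of an Iteration}
Carry out Step 1 of Section~\ref{sec:alg}. Let $\theta_j:=2^j\beta$, and let $h_0(p)$ be the last vertex of the piece $p$. For $j=1,\dots,J$, truncate each piece at $h_{j-1}(p)$ and apply Lemma~\ref{lem:pin} with threshold $\theta_j$, once to the main pieces and once to the secondary pieces. Call the resulting pins $h_j(p)$, and put $h_{J+1}(p):=s$.

For $1\le j\le J+1$, let $\sigma_j(p)$ be the part of $p$ from $h_j(p)$ to $h_{j-1}(p)$. Then $p=\sum_j\sigma_j(p)$, and for every edge $e$,
\begin{equation}\label{eq:seg}
\sum_{p:e\in\sigma_j(p)}\mu_p\le2\theta_j.
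\end{equation}
For $j\le J$ this is Lemma~\ref{lem:pin}(a). For $j=J+1$ it holds because $\hat x(e)\le L+\frac12\le\theta_{J+1}$.

For $1\le j\le J$, a \emph{group of level $j$} is a maximal nonempty set $B$ of pieces of the same kind (main or secondary) with a common pin $h_j(p)\ne s$. Its total mass $\mu(B)$ is at least $\theta_j$. Starting with $\rho^1_p:=\rho_p$ from~\eqref{eq:rho}, define for each group $B$ of level $j$
\begin{equation}\label{eq:avg}
\Delta_B:=\sum_{p\in B}\mu_p\rho^j_p,\qquad\rho^{j+1}_p:=\frac{\Delta_B}{\mu(B)}\quad\text{for }p\in B.
\end{equation}
If $h_j(p)=s$, put $\rho_p^{j+1}:=0$. In words, the change at a pin is passed towards the source in proportion to the masses. All these quantities are linear in $\chi$. Let $\mathcal B$ be the set of groups of level $1$ that consist of main pieces. We identify such a group with its set of demands.

\begin{claim}\label{claim:signs}
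One can compute $\chi\in\{-1,1\}^D$ such that $|\Delta_B|\le\beta$ for all groups $B$ of all levels, and $|\sum_{g\in B}\chi_g|\le\beta$ for all $B\in\mathcal B$.
\end{claim}
\begin{proof}
Let $A$ be the matrix whose rows are these linear forms. To bound the column of $g$, evaluate the forms at the unit vector of $g$. Then $\sum_p\mu_p|\rho^1_p|=2r_g\le1$, and by~\eqref{eq:avg},
\[
\sum_p\mu_p|\rho_p^{j+1}|=\sum_{B\text{ of level }j}|\Delta_B|\le\sum_p\mu_p|\rho_p^j|.
\]
So each level contributes at most $1$ to the $\ell_1$-norm of the column. The rows $\sum_{g\in B}\chi_g$ contribute at most $1$ more. Now apply Theorem~\ref{thm:bf} with $\Delta=J+1$.
\end{proof}

With this choice of $\chi$, define
\[
\tilde x:=\sum_{j=1}^{J+1}\sum_p\mu_p(1+\rho^j_p)\,\sigma_j(p).
\]
Replacing $\chi$ by $-\chi$ if necessary, we may assume that $w^\top\tilde x\le w^\top\hat x$.

\begin{claim}\label{claim:flow}
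We have $|\rho^j_p|\le2^{1-j}$ for all $p$ and $j$. The vector $\tilde x$ is a flow for $D$ with $\norm{\tilde x-\hat x}\le2\beta^2$.
\end{claim}
\begin{proof}
The first bound is (P1) for $j=1$, and for $j\ge2$ we have $|\rho^j_p|\le\beta/\theta_{j-1}=2^{1-j}$. In particular, $\tilde x\ge0$. The excess of $\tilde x-\hat x$ at a vertex $v\ne s$ equals
\[
\sum_{p:h_0(p)=v}\mu_p\rho^1_p+\sum_{j=1}^J\ \sum_{p:h_j(p)=v}\mu_p(\rho^{j+1}_p-\rho^j_p),
\]
which is zero by (P2) and~\eqref{eq:avg}. By~\eqref{eq:seg}, $\norm{\tilde x-\hat x}\le\sum_{j=1}^{J+1}2\theta_j2^{1-j}=4\beta(J+1)=2\beta^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:load}]
A group $B\in\mathcal B$ has mass $|B|/2\ge\theta_1$, so $|B|\ge4\beta\ge16$. By Claim~\ref{claim:signs}, at least $(|B|-\beta)/2\ge|B|/4$ of its demands have $\chi_g=1$. Choose $\lfloor|B|/4\rfloor$ of them from each $B\in\mathcal B$, and let $F$ be the set of chosen demands. For $g\in D$, let $T_g:=\sigma_1(P_g)$ and let $H_g:=P_g-T_g$ be the part of $P_g$ before it. Define
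\[
z:=\sum_{B\in\mathcal B}\frac{\lfloor|B|/4\rfloor}{|B|}\sum_{g\in B}H_g.
\]
This vector has the excesses required in Lemma~\ref{lem:finish}. The coefficients lie in $[\frac15,\frac14]$, and $H_g=0$ if $g$ lies in no group of $\mathcal B$. Hence
\[
\tfrac15\sum_{g\in D}H_g\le z\le\tfrac14\sum_{g\in D}H_g.
\]
For $j\ge2$, the coefficient of $\sigma_j(P_g)$ in $\tilde x$ is at least $\frac14$, by Claim~\ref{claim:flow}. For $g\in F$, the coefficient of $T_g$ is $d(g)$, by (P3). Thus~\eqref{eq:room} holds, and Lemma~\ref{lem:finish} gives a partial routing of $x$ with error $\frac12+2\beta^2+1\le3\beta^2$.

Now fix an edge $e$. We have $\sum_gP_g(e)\ge f(e)-1\ge x(e)-1$. By Lemma~\ref{lem:pin}(a), fewer than $2\theta_1=4\beta$ of the paths $T_g$ contain $e$. Therefore $z(e)\ge(x(e)-1-4\beta)/5\ge x(e)/5-\beta$. By Lemma~\ref{lem:finish}, the routed demands put a load of at least $x(e)/10-\beta$ on $e$. It follows that
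\[
x'(e)\le x(e)+2\beta^2+\tfrac32-\big(\tfrac1{10}x(e)-\beta\big)\le\tfrac9{10}x(e)+3\beta^2.\qedhere
\]
\end{proof}

\subsection{Completing the Proof}
Consider a normalized instance whose loads are at most $L$. We iterate as in the proof of Theorem~\ref{thm:main}, with Lemma~\ref{lem:load} in place of Theorem~\ref{thm:round}. An iteration that starts with maximum load $L'\ge2$ has error $\Oh(\log^2L')$, and it leaves a flow with maximum load at most $\frac9{10}L'+\Oh(\log^2L')$. This is at most $\frac{19}{20}L'$ whenever $L'$ exceeds an absolute constant $L_0$. After $\Oh(\log L)$ iterations, the remaining flow therefore has loads at most $L_0$. Theorem~\ref{thm:sku} makes it unsplittable and changes each load by at most $L_0+1$. The cost never increases, and the total error is $\Oh(\log^3L)$.

In a general instance, the class $D_j$ has loads at most $2^jL$ after scaling. The errors of the classes sum to $\sum_{j\ge0}2^{-j}\cdot\Oh((j+\log L)^3)\cdot\Dmax\le C\log^3L\cdot\Dmax$, for an absolute constant $C$. This proves (a).

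For (b), let $L:=C'/\varepsilon^2$, where $C'$ is an absolute constant so large that $L\ge2$ and $C\log^3L\le\varepsilon L$. Replace each edge $e$ with $x(e)>0$ by $\lceil x(e)/(L\Dmax)\rceil\le k$ parallel copies of the same cost, and divide its load equally among them. Applying (a) and merging the copies gives
\[
|y(e)-x(e)|\le\Big(\frac{x(e)}{L\Dmax}+1\Big)C\log^3L\cdot\Dmax\le\varepsilon\cdot x(e)+\Oh(\log^3(1/\varepsilon))\cdot\Dmax.
\]
This completes the proof of Theorem~\ref{thm:free}.

\section{Proof of Theorem~\ref{thm:tw}}\label{sec:tw}
We may assume that $G$ is directed, since replacing each undirected edge by two opposite edges at most doubles the violation. We may also assume that $k\le m$. To see this, consider the polytope of all nonnegative values on the paths of $x$ that give the same loads and meet the same demands. A vertex has at most $k+m$ nonzero entries. It therefore splits at most $m$ demands, and we fix the paths of the others.

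Again each iteration routes a constant fraction of the demands. This time the pins come from the tree decomposition, by a standard argument.

\begin{claim}\label{claim:parts}
For any $b\ge1$, one can compute a set $W\subseteq V$ and a partition of $E$ into at most $12k/b+1$ parts with the following properties. Each part is incident to at most $2(\tau+1)$ vertices of $W$. Each vertex outside $W$ is incident to at most one part. For each part, at most $b$ demands have an endpoint outside $W$ that is incident to it.
\end{claim}
\begin{proof}
Root the decomposition tree and, by duplicating bags, make it binary. Charge each of the $2k$ endpoints to the highest node whose bag contains it. Going from the leaves to the root, mark a node if its subtree holds more than $b$ charges, and then erase these charges. At most $2k/b$ nodes are marked. Mark also all lowest common ancestors of marked nodes, which at most doubles their number.

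Let $W$ be the union of the marked bags. Each component of the unmarked nodes received at most $b$ charges and is adjacent to at most two marked nodes. There are at most $8k/b+1$ components. Assign each edge to a node whose bag contains both its ends, and form one part for each marked node and one for each component. A vertex of $W$ that occurs in a component also occurs in an adjacent marked bag. A vertex outside $W$ occurs in only one component, and its charges lie there. This gives all three properties.
\end{proof}

\subsection{Description of an Iteration}
Let $k$ now denote the number of remaining demands, and let their flow use paths $p$ with values $\mu_p$. If $k<16(\tau+1)^2$, route each demand on the cheapest of its paths and stop. (In part (a), take all costs to be zero.) This adds $\Oh(\tau^2)\cdot\Dmax$ to each load.

Otherwise, apply Claim~\ref{claim:parts} with $b:=192(\tau+1)^2$, and cut every path at its vertices in $W$. Each resulting segment lies in a single part. Call a segment \emph{inner} if both its ends are in $W$, and \emph{outer} otherwise. The \emph{type} of an inner segment consists of its part, its first vertex and its last vertex. The number of types is at most $4(\tau+1)^2(12k/b+1)\le k/2$. For each type $\gamma$ that occurs, let $M_\gamma$ be the total value of its segments and let $U_\gamma$ be their weighted average, which is a unit flow.

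Consider all nonnegative path values $\mu'$ that meet the demands and give total value $M_\gamma$ to each type $\gamma$. Choose a vertex of this polytope that minimizes the total cost of the outer segments. It has at most $k+k/2$ nonzero entries, so the set $F$ of demands that use a single path has size at least $k/2$.

Use the values $\mu'$, and replace each inner segment of type $\gamma$ by $U_\gamma$. Every demand still has a flow of the correct value, possibly containing cycles. The inner segments contribute $\sum_\gamma M_\gamma U_\gamma$ to the loads, exactly as before. The outer segments through any edge belong to at most $b$ demands. Thus each load grows by at most $b\cdot\Dmax$, and the cost does not grow.

For each part and each $u\in W$ incident to it, consider the inner segments of demands in $F$ that lie in this part and start at $u$. They define a single-source instance within the part, with at most $k$ demands, and the corresponding flows $d(g)U_\gamma$ sum to a flow for it. Make this flow unsplittable, by Theorem~\ref{thm:dgg} for (a) and by Corollary~\ref{cor}(b) for (b). Each edge lies in at most $2(\tau+1)$ of these instances, so its load grows by $\Oh(\tau)\cdot\Dmax$ or $\Oh(\tau\log m)\cdot\Dmax$, respectively. Every demand in $F$ now follows a single walk, which we shorten to a path and fix.

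Decompose the flow of each other demand $g$ into at most $m$ paths and discard the cycles. To keep the encoding length polynomial, round the path values down to multiples of $d(g)/m^2$ and add the remainder to the cheapest of these paths. Over all demands, this adds at most $\Dmax$ to each load and does not increase the cost.

The number of demands halves in each iteration, so there are $\Oh(\log m)$ iterations. Summing the errors proves (a) and (b).

\subsection{The Lower Bound}
We use a recursive halving construction. Each digraph $G_i$ has a distinguished directed path, its \emph{spine}. The digraph $G_0$ is a single edge and has no demands. To form $G_{i+1}$, take two copies of $G_i$, with spines from $u_1$ to $v_1$ and from $u_2$ to $v_2$, and join these into one spine by the edge $(v_1,u_2)$. Add a unit demand $g$ between two new vertices, together with the edges $(s_g,u_1)$, $(s_g,u_2)$, $(v_1,t_g)$ and $(v_2,t_g)$. Send half of $g$ along each of the two old spines. In the final digraph, let the capacities equal the loads.

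The digraph $G_i$ has $\Theta(2^i)$ edges. By induction, it has a tree decomposition of width at most $3$ in which some bag contains both ends of the spine: the new bags are $\{u_1,v_1,u_2,v_2\}$, $\{s_g,u_1,u_2\}$ and $\{t_g,v_1,v_2\}$. Each copy of $G_0$ in $G_i$ has capacity $i/2$.

Sources have no incoming edges and sinks have no outgoing edges. Hence every path for a demand contains the whole spine of one of its two copies. Given an unsplittable flow, start with $G_i$ and repeatedly pass to such a copy. After $i$ steps we reach an edge with load at least $i$. Its capacity is exceeded by $i/2=\Omega(\log m)$, which completes the proof of Theorem~\ref{thm:tw}.

\section{Conclusion}
In every acyclic digraph, a single-source flow can be made unsplittable at no extra cost and with a two-sided additive error of $\Oh(\log k)\cdot\Dmax$. Whether $\Oh(\Dmax)$ suffices remains open. By Theorems~\ref{thm:main} and~\ref{thm:free}, an instance that forces error $\alpha\cdot\Dmax$, for large $\alpha$, needs $2^{\Omega(\alpha)}$ demands and an edge of load $2^{\Omega(\alpha^{1/3})}\cdot\Dmax$. For arbitrary source-sink pairs, a logarithmic violation is the correct order in digraphs of bounded treewidth. Our lower bound relies on the directions of the edges, so the question from~\cite{AK25} of a constant bound for undirected series-parallel graphs also remains open.

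\begin{thebibliography}{STVZ26}
\small
\bibitem[AK25]{AK25} D.~Alem\'an-Espinosa and N.~Kumar. Unsplittable multicommodity flows in outerplanar graphs. arXiv:2505.13635, 2025.
\bibitem[AKPS26]{AKPS26} D.~Alem\'an-Espinosa, N.~Kumar, J.~Poremba and F.~B.~Shepherd. Unsplittable flow cut gap in undirected graphs. In \emph{Proc.\ SODA}, 2026.
\bibitem[AS26]{AS26} D.~Alem\'an-Espinosa and N.~Schlomberg. Pinning on tight cuts: improved algorithm and bounds for unsplittable multicommodity flows in outerplanar graphs. In \emph{Proc.\ ICALP}, 2026. arXiv:2606.04456.
\bibitem[BF81]{BF81} J.~Beck and T.~Fiala. ``Integer-making'' theorems. \emph{Discrete Applied Mathematics} 3, 1981.
\bibitem[BLRT26]{BLRT26} K.~B\'erczi, S.~Liu, V.~Reis and J.~Tarnawski. Weighted equitability and matroid-constrained discrepancy. arXiv:2608.13983, 2026.
\bibitem[Boh90]{Boh90} G.~Bohus. On the discrepancy of 3 permutations. \emph{Random Structures \& Algorithms} 1, 1990.
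\bibitem[DGG99]{DGG99} Y.~Dinitz, N.~Garg and M.~X.~Goemans. On the single-source unsplittable flow problem. \emph{Combinatorica} 19, 1999.
\bibitem[Kle96]{Kle96} J.~M.~Kleinberg. Single-source unsplittable flow. In \emph{Proc.\ FOCS}, 1996.
\bibitem[KS02]{KS02} S.~G.~Kolliopoulos and C.~Stein. Approximation algorithms for single-source unsplittable flow. \emph{SIAM Journal on Computing} 31, 2002.
\bibitem[MS22]{MS22} S.~Morell and M.~Skutella. Single source unsplittable flows with arc-wise lower and upper bounds. \emph{Mathematical Programming} 192, 2022.
\bibitem[MSW25]{MSW25} M.~Majthoub Almoghrabi, M.~Skutella and P.~Warode. Integer and unsplittable multiflows in series-parallel digraphs. In \emph{Proc.\ IPCO}, 2025.
\bibitem[PS26]{PS26} J.~Poremba and F.~B.~Shepherd. A family of well-behaved multiflow instances. arXiv:2611.03858, 2026.
\bibitem[RHQ26]{RHQ26} A.~F.~Ramos, D.~B.~Hulak and R.~J.~G.~B.~de Queiroz. A formal counterexample to the cost-preserving single-source unsplittable flow conjecture. \emph{Archive of Formal Proofs}, 2026. Verifies the example announced by D.~Rybin in July 2026.
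\bibitem[RT87]{RT87} P.~Raghavan and C.~D.~Thompson. Randomized rounding: a technique for provably good algorithms and algorithmic proofs. \emph{Combinatorica} 7, 1987.
\bibitem[Sku02]{Sku02} M.~Skutella. Approximating the single source unsplittable min-cost flow problem. \emph{Mathematical Programming} 91, 2002.
\bibitem[SSW98]{SSW98} A.~Schrijver, P.~Seymour and P.~Winkler. The ring loading problem. \emph{SIAM Journal on Discrete Mathematics} 11, 1998.
\bibitem[STVZ26]{STVZ26} C.~Swamy, V.~Traub, L.~Vargas Koch and R.~Zenklusen. Unsplittable cost flows from unweighted error-bounded variants. In \emph{Proc.\ SOSA}, 2026.
\bibitem[TVZ24]{TVZ24} V.~Traub, L.~Vargas Koch and R.~Zenklusen. Single-source unsplittable flows in planar graphs. In \emph{Proc.\ SODA}, 2024. arXiv:2308.02651.
\end{thebibliography}

\end{document}
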